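\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
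\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Non-vanishing of almost all triple product central values in a $5$-adic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured $100\%$ non-vanishing of central values for families of $L$-functions of degrees six and eight. Let $h$ vary over the weight two newforms of level $2\cdot 5^n$ with $a_2(h)=1$, of which there are $4\cdot 5^{n-3}+O(1)$. Fix weight two newforms $f$ and $g$, subject to local conditions at $2$ and $5$, such that $f$ has no CM and $g$ is not a twist of $f$. We show that $L(\frac12,f\times g\times h)\neq 0$ with $O(n5^{n/2})$ exceptions. The same holds for $L(\frac12,\Ad f\times h)$ among the $h$ for which its root number is $+1$.

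No moments of $L$-functions are estimated. The trilinear periods are interpolated by a $5$-adic measure invariant under a split torus. Using the $p$-adic local Langlands correspondence, we show that the invariant measures of a given sign form a generically cyclic module over the centre of a block.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper establishes the non-vanishing conjecture for central values, with an error term of square root size, for triple product and $\GL_3\times\GL_2$ $L$-functions along a tower of levels. The results on $L$-values are Theorems~\ref{thm, triple} and~\ref{thm, adjoint}. Both are deduced from Theorem~\ref{thm, measure}, which concerns $p$-adic measures.

\subsection{Context}
In a natural family of self-dual $L$-functions, the central value is conjectured to be non-zero for $100\%$ of the members for which no functional equation forces a zero. This is a basic prediction of the Katz--Sarnak philosophy \cite{KS}. The classical cases in which it is known are twists by characters of $p$-power conductor, after Rohrlich \cite{Ro} and Vatsal \cite{Va}. There the characters of a given conductor fall into boundedly many Galois orbits, so that one non-zero value yields many.

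When it is a newform $h$ that varies, the standard tool is the mollified second moment. For $L(\frac12,h)$ in the level aspect, this reaches half of the forms with root number $+1$; see Iwaniec--Sarnak \cite{IS}, and Balkanova--Frolenkov \cite{BF} for prime power levels. In higher degree the conductor is too large compared with the family. There are about $N$ newforms of level $N$, while their twists by a fixed form on $\GL_3$, or on $\GL_2\times\GL_2$, have conductor about $N^3$, or $N^4$. For $\GL_3\times\GL_2$, first moments give the existence of non-zero values, by Li \cite{Li} in the spectral aspect and Khan \cite{Kh} in the level aspect. For triple products there are the exact averages of Feigon--Whitehouse \cite{FW} and the subconvex bounds of Hu--Michel--Nelson \cite{HMN}. These results do not reach a positive proportion. We know of no earlier $100\%$ non-vanishing theorem for primitive $L$-functions of degree six or eight in which the varying factor runs over the newforms of growing level.

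We obtain such a theorem for the levels $2\cdot 5^n$. The fixed forms may have any conductor and any ramification away from $2$ and $5$.

\subsection{Main results}
\subsubsection{Set-up}
All newforms in this paper have weight two and trivial character, and $L$-functions are centred at $s=\frac12$. Put
\[
\CF_n=\{\text{newforms $h$ of level $2\cdot 5^n$ with $a_2(h)=1$}\}.
\]
The last condition says that the local component at $2$ is the Steinberg representation. Let $\varepsilon(h)$ be the root number, and put $\CF_n^{\pm}=\{h\in\CF_n\mid \varepsilon(h)=\pm1\}$. Then
\begin{equation}\label{eq, count}
|\CF_n|=4\cdot 5^{n-3}+O(1),\qquad |\CF_n^{\pm}|=2\cdot 5^{n-3}+O(5^{n/2})
\end{equation}
(cf.~Lemma~\ref{lem, count}). Fix embeddings of $\ov\Q$ into $\mathbb{C}$ and $\ov\Q_5$. We consider pairs of newforms $(f,g)$ as follows.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item The local components of $f$ and $g$ at $2$ are isomorphic and square-integrable.
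\item The levels of $f$ and $g$ are prime to $5$, and $a_5(f)=a_5(g)$ is a $5$-adic unit.
\item The form $f$ does not have complex multiplication.
\end{enumerate}
\end{assumption}

For example, $f$ and $g$ may come from any two elliptic curves over $\Q$ which have split multiplicative reduction at $2$ and isogenous ordinary reductions at $5$.

\subsubsection{Triple products}
Our first result is the following.

\begin{thm}\label{thm, triple}
Let $f$ and $g$ be newforms satisfying Assumption~\ref{ass}, and suppose that $g$ is not a twist of $f$. Then
\[
\#\{h\in\CF_n\mid L(\tfrac12,f\times g\times h)=0\}\ll_{f,g} n5^{n/2}.
\]
In particular, $L(\frac12,f\times g\times h)\neq0$ for $100\%$ of $h\in\CF_n$ as $n\to\infty$.
\end{thm}

\subsubsection{Rankin--Selberg products for $\GL_3\times\GL_2$}
Let $\Ad f$ be the adjoint lift of $f$ to $\GL_3$, so that
\begin{equation}\label{eq, factor}
L(s,f\times f\times h)=L(s,h)\,L(s,\Ad f\times h).
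\end{equation}

\begin{thm}\label{thm, adjoint}
Let $f$ be a non-CM newform of level prime to $5$ which is square-integrable at $2$ and ordinary at $5$. Then
\[
\#\{h\in\CF_n^{+}\mid L(\tfrac12,\Ad f\times h)=0\}\ll_{f} n5^{n/2}.
\]
\end{thm}

\begin{remark}\leavevmode
\begin{enumerate}
\item[i)] Under Assumption~\ref{ass}, the local root number of $f\times g\times h$ is $-1$ exactly at $2$ and $\infty$ (cf.~\cite{Pr}). So the global one is $+1$, and by \eqref{eq, factor} the root number of $\Ad f\times h$ is $\varepsilon(h)$. Thus Theorem~\ref{thm, adjoint} omits only the forms with a forced zero.
\item[ii)] The exceptional sets have density zero. Hence any finite number of the above central values are simultaneously non-zero for $100\%$ of $h\in\CF_n^+$.
\end{enumerate}
\end{remark}

\subsubsection{Invariant measures}
By the Jacquet--Langlands correspondence, each $h\in\CF_n$ gives a function $v_h$ on a compact quotient $X$ of $\PGL_2(\Q_5)$. It is fixed by the maximal compact subgroup $T_0$ of the diagonal torus $T$. The Weyl element $w$ acts as an involution on the $T$-invariant measures on $X/T_0$.

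\begin{thm}\label{thm, measure}
Let $\mu$ be a non-zero bounded $T$-invariant measure on $X/T_0$, with values in a finite extension of $\Q_5$, such that $w\mu=\varepsilon\mu$ for a sign $\varepsilon$. Then
\[
\#\{h\in\CF_n^{\varepsilon}\mid \mu(v_h)=0\}\ll_{\mu} n5^{n/2}.
\]
\end{thm}

\subsection{About the proofs}
\subsubsection{Signed measures}
The invariant measures form a finitely generated module $N=N^+\oplus N^-$ over the centre $Z$ of a block of representations of $\PGL_2(\Q_5)$. By results of Pa\v{s}k\=unas \cite{Pa} and Colmez \cite{Co}, the fibre of $N$ at a newform has dimension at most two. Both signs occur, and so each $N^{\varepsilon}$ has a one-dimensional fibre. It follows that the zeros of $h\mapsto\mu(v_h)$ on $\bigcup_n\CF_n^\varepsilon$ are zeros of a single element of $Z$. They are counted by an argument of Y.~Hu \cite{Hu}, which refines the work of Calegari--Emerton \cite{CE} and Marshall \cite{Ma}.

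The idea of splitting a rank two local module into two lines according to root numbers, and of reading a $p$-adic $L$-function as a coordinate on one of them, is due to Rubin \cite{Ru} in the CM case. Its general form is the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. The splitting of $N$ is an automorphic counterpart of the latter, although we do not need to compare the two.

\subsubsection{The triple product measure}
Products of translates of the ordinary vectors of $f$ and $g$ satisfy a distribution relation, and so define a bounded measure. It is $T$-invariant because the two unit roots agree. The construction is of the same kind as the theta elements of Bertolini--Darmon \cite{BD} and Hsieh \cite{Hs}. As in Loeffler's work \cite{Lo}, no slope condition is imposed on the varying form. We show that the relevant signed parts of this measure are non-zero by mixing, and pass from periods to $L$-values by the theorem of Harris--Kudla \cite{HK}.

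\subsection{Vistas}
We do not treat other towers of levels. For the tower $2\cdot5^n$ the pro-$5$ Iwahori subgroup acts simply transitively on $X$, so that the image of $Z$ in the endomorphisms of completed homology is a domain. In general there are several irreducible components, and one would have to show that the triple product measure is non-zero on each. We also do not know how to remove the condition $a_5(f)=a_5(g)$: in its absence the measure transforms under a character of $T$, which is usually not preserved by $w$.

\subsection{Plan}
Section~\ref{s, tower} describes the space $X$, its newforms and its invariant measures. Section~\ref{s, zeros} bounds the number of newforms at which an element of $Z$ vanishes. Theorem~\ref{thm, measure} is proved in Section~\ref{s, signed}, and Theorems~\ref{thm, triple} and~\ref{thm, adjoint} in Section~\ref{s, triple}.

\subsection*{Conventions}
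From now on $p=5$. Put $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$. Let $K_m\subset K$ be the principal congruence subgroup of level $p^m$, and $G^+\subset G$ the image of $\mathrm{SL}_2(\Q_p)$. Put
\[
t=\begin{pmatrix}p&0\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad u^-(x)=wu(x)w.
\]
Then $T=T_0\times t^{\Z}$ with $T_0\cong\Z_p^\times$, and in $G$ we have
\[
tw=wt^{-1},\qquad tu(x)t^{-1}=u(px),\qquad tu^-(x)t^{-1}=u^-(x/p).
\]
For $a\ge0$ and $b\geq1$, let $K(a,b)$ be the group $u(p^a\Z_p)\,T_0\,u^-(p^b\Z_p)$. Thus $I=K(0,1)$ is the Iwahori subgroup. Let $P$ be its pro-$p$ Sylow subgroup. Groups act on functions by right translation.

Let $L$ be a finite extension of $\Q_p$, which may be enlarged, with integer ring $\CO$, uniformiser $\varpi$ and residue field $k$.

\section{The quaternionic tower}\label{s, tower}
This section is elementary. Its main result is Proposition~\ref{prop, detect}, by which newforms and invariant measures detect each other.

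\subsection{Set-up}
Let $B$ be the definite quaternion algebra over $\Q$ of discriminant $2$, let $R$ be the Hurwitz order, and let $\bG$ be the algebraic group $B^\times/\Q^\times$. For odd $\ell$, identify $R\otimes\Z_\ell$ with $M_2(\Z_\ell)$. Put
\[
\CX=\bG(\Q)\backslash\bG(\A_{\mathrm f}),\qquad
U=\bG(\Q_2)\times\prod_{\ell\nmid 2p}\PGL_2(\Z_\ell),\qquad X=\CX/U .
\]
The groups $\bG(\Q_2)$ and $U$ are compact. We give $\CX$ and $X$ their invariant probability measures.

\begin{lem}\label{lem, torsor}
The group $P$ is torsion-free and acts simply transitively on $X$.
\end{lem}
\begin{proof}
If $\gamma\in G$ had order $5$, then $\mathrm{tr}(\gamma)^2/\det(\gamma)=2+\zeta+\zeta^{-1}$ for a primitive fifth root of unity $\zeta$. This is impossible since $\sqrt5\notin\Q_5$.

As $R$ has class number one, we have $X=\Gamma_0\backslash K$ with $\Gamma_0=R[1/2]^\times/\Z[1/2]^\times$. This group is generated by $R^\times/\{\pm1\}$ and $1+i$, and has order $24$. Since $[K:P]=24$ and $\Gamma_0\cap P=1$, it follows that $K=\Gamma_0P$.
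\end{proof}

The group $K(a,b)\cap P$ has index $4$ in $K(a,b)$ and index $p^{a+b-1}$ in $P$. Hence
\begin{equation}\label{eq, volume}
\text{each $K(a,b)$-orbit on $X$ has volume $jp^{1-a-b}$ for some $j\in\{1,2,3,4\}$.}
\end{equation}

\subsection{Newforms}
For a newform $h$ which is square-integrable at $2$, let $\sigma_h\subset C^\infty(\CX,\ov\Q)$ be its Jacquet--Langlands transfer and $\pi_h$ its local component at $p$. The Steinberg representation at $2$ corresponds to the trivial representation of $\bG(\Q_2)$. The characters of $G$ are quadratic, hence trivial on $P$. So Lemma~\ref{lem, torsor} and multiplicity one give
\begin{equation}\label{eq, spectral}
C^\infty(X,\ov\Q)=\ov\Q\oplus\bigoplus_{n\geq2}\bigoplus_{h\in\CF_n}\pi_h .
\end{equation}
Here $\CF_0$ and $\CF_1$ are empty, as the $I$-invariant functions on $X$ are constant.

For $h\in\CF_n$, let $v_h\in\pi_h^{K(0,n)}$ be a new vector. By \cite{Ca1}, for $m\geq n$ the vectors $t^{-j}v_h$ with $0\le j\le m-n$ form a basis of $\pi_h^{K(0,m)}$. Therefore
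\begin{equation}\label{eq, free}
\pi_h^{T_0}\text{ is a free $\ov\Q[t^{\pm1}]$-module with basis $v_h$.}
\end{equation}
The local root numbers of $h$ at $2$ and $\infty$ are both $-1$. So $\varepsilon(h)$ is the Atkin--Lehner eigenvalue at $p$:
\begin{equation}\label{eq, AL}
wt^nv_h=\varepsilon(h)v_h .
\end{equation}

\begin{lem}\label{lem, count}
The estimates \eqref{eq, count} hold.
\end{lem}
\begin{proof}
Let $d_n$ be the cardinality of $X/K(0,n)=\Gamma_0\backslash\mathbb{P}^1(\Z/p^n)$. A non-trivial element of $\Gamma_0$ has order prime to $p$, and so has at most two fixed points on $\mathbb{P}^1(\Z/p^n)$. Hence $d_n=5^{n-1}/4+O(1)$, and
\[
|\CF_n|=d_n-2d_{n-1}+d_{n-2}=4\cdot5^{n-3}+O(1).
\]

Let $r_n$ be the number of fixed points of the involution $wt^n$ on $X/K(0,n)$. For $h\in\CF_m$ with $m\le n$, this involution sends $t^{-j}v_h$ to $\varepsilon(h)t^{-(n-m-j)}v_h$. Its trace on $\pi_h^{K(0,n)}$ is thus $\varepsilon(h)$ if $n-m$ is even, and $0$ otherwise. It follows that $|\CF_n^+|-|\CF_n^-|=r_n-r_{n-2}$.

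Write $X=\Gamma\backslash G$. Then $X/K(0,n)$ is the set of $\Gamma$-orbits of oriented geodesic paths of length $n$ in the tree of $G$, and $wt^n$ reverses the orientation. A fixed point comes from a path reversed by some $\gamma\in\Gamma$, which then fixes its midpoint. Up to $\Gamma$, there are $O(1)$ choices for the midpoint and for $\gamma$, and the path is then determined by its first half. Hence $r_n=O(p^{n/2})$.
\end{proof}

\subsection{Invariant measures}
\begin{defn}
Let $N$ be the module of $t$-invariant $\CO$-linear maps $C(X/T_0,\CO)\to\CO$. The element $w$ normalises $T_0$ and $T$, and we put $N^{\pm}=\{\mu\in N\mid w\mu=\pm\mu\}$. Thus $N=N^+\oplus N^-$.
\end{defn}

We extend measures linearly to locally constant $\ov\Q_p$-valued functions.

\begin{prop}\label{prop, detect}\leavevmode
\begin{enumerate}
\item If $\mu\in N$ is non-zero, then $\mu(v_h)\neq0$ for some $n$ and some $h\in\CF_n$.
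\item If $h\in\CF_n^\varepsilon$, then $\mu(v_h)\neq0$ for some $\mu\in N^{\varepsilon}$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\mu$ kills every $v_h$. By \eqref{eq, spectral} and \eqref{eq, free}, it is then a multiple of the invariant probability measure. The latter is $p$-adically unbounded on $X/T_0$ by \eqref{eq, volume}. So $\mu=0$, proving part (1).

For part (2), we may enlarge $L$ so that $v_h$ is $L$-valued. We claim that $v_h$ is not in the closure of $(t^{-1}-1)C(X/T_0,L)$. Suppose otherwise. Then for each $r$ there is a locally constant $F:X/T_0\to L/\varpi^r\CO$ such that, modulo $\varpi^r\CO$,
\[
F=t^{-1}F-v_h,\qquad\text{and hence}\qquad F=tF+tv_h .
\]
The function $F$ is fixed by $u(p^a\Z_p)$ and $u^-(p^b\Z_p)$ for large $a$ and $b$. If $a\geq1$, the first equation shows that it is fixed by $u(p^{a-1}\Z_p)$. If $b\geq n$, the second shows that it is fixed by $u^-(p^{b-1}\Z_p)$. By induction, $F$ is fixed by $K(0,n-1)$. As $r$ is arbitrary, $v_h$ lies in the closure of $(t^{-1}-1)C(X/K(0,n-1),L)$. This space is finite-dimensional and so closed. Projecting to $\pi_h$, we contradict \eqref{eq, free}.

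By the Hahn--Banach theorem, there is $\mu\in N$ with $\mu(v_h)\neq0$. By \eqref{eq, AL} we have $wv_h=\varepsilon t^nv_h$, and so $(w\mu)(v_h)=\varepsilon\mu(v_h)$. Hence $\mu+\varepsilon w\mu\in N^\varepsilon$ is as required.
\end{proof}

\section{Zeros of central elements}\label{s, zeros}
In this section we let the centre of a block act on functions on $X$. The main result is Proposition~\ref{prop, zeros}.

\subsection{The block of the trivial representation}
Let $\omega$ be the mod $p$ cyclotomic character, viewed as a character of $\Q_p^\times$. Let $\Ind$ denote unnormalised induction from the Borel subgroup. The irreducible $k$-representations
\[
\fB=\{\mathbf 1,\ \St,\ \Ind(\omega\otimes\omega^{-1})\}
\]
form a block of the category of locally finite smooth $\CO$-torsion representations of $G$ \cite[\S\S5, 10]{Pa}. Admissible representations are locally finite by \cite[Thm.~2.3.8]{Em}.

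Let $Z$ be the centre of this block. It acts on every object, and commutes with every morphism. Let $\CP$ be the Pontryagin dual of the injective envelope of $\mathbf 1$. Let $\fC$ be the category of Pontryagin duals of the admissible objects of the block. It is abelian, and its objects are compact $Z$-modules which are finitely generated over the Noetherian ring $\CO[\![K]\!]$. For $Y\in\fC$, the space $\Hom^{\rm cont}_{\CO}(Y,L)$ is an admissible unitary Banach representation of $G$, with an action of $Z$ and with continuous dual $Y[1/p]$. We say that such a Banach representation \textit{belongs to} $\fB$.

An absolutely irreducible unitary Banach representation is called \textit{ordinary} if it is a subquotient of the continuous induction of a unitary character. It is then a character, a twist of the continuous Steinberg representation, or the whole induced representation.

We recall the following from \cite[Thms.~1.3, 1.5 and \S\S10.5--10.6]{Pa}, which applies as $p\geq5$.

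\begin{thm}[Pa\v{s}k\=unas]\label{thm, Pa}\leavevmode
\begin{enumerate}
\item The ring $Z$ is a complete Noetherian local $\CO$-algebra with residue field $k$. The endomorphism ring of the sum of the injective envelopes of the members of $\fB$ is finite over $Z$.
\item The map $Z\to\End(\CP)$ is an isomorphism.
\item Let $\Pi$ be an absolutely irreducible non-ordinary Banach representation belonging to $\fB$. Then $\Pi$ is Colmez's representation $\Pi(V)$ for an absolutely irreducible two-dimensional representation $V$ of $\mathrm{Gal}(\ov\Q_p/\Q_p)$. Any irreducible Banach representation belonging to $\fB$ on which $Z$ acts by the same character as on $\Pi$ is isomorphic to $\Pi$.
\end{enumerate}
\end{thm}

Let $\fm$ be the maximal ideal of $Z$. An admissible representation has a socle of finite length, and so embeds in a finite sum of injective envelopes. Hence part (1) gives:
\begin{equation}\label{eq, finite length}
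Y/\fm Y\text{ has finite length for every }Y\in\fC .
\end{equation}

Put $H=C(X,L)$, and let $M=\CO[\![X]\!]$ be the Pontryagin dual of $C^\infty(X,L/\CO)$. Thus $H=\Hom_\CO^{\rm cont}(M,L)$.

\begin{lem}\label{lem, M}
The module $M$ is free of rank one over $\CO[\![P]\!]$. It is a quotient of $\CP$ and lies in $\fC$.
\end{lem}
\begin{proof}
The first assertion is Lemma~\ref{lem, torsor}, and it implies that $C^\infty(X,L/\CO)$ is admissible. Any non-zero subrepresentation of $C^\infty(X,k)$ has a non-zero $P$-fixed vector, which is constant. So the socle of $C^\infty(X,L/\CO)$ is $\mathbf 1$, and the rest follows.
\end{proof}

The action of $Z$ on $H$ commutes with $G$ and with the Hecke operators away from $2p$. So for $h\in\CF_n$ it preserves the line spanned by $v_h$, and acts on $\pi_h\otimes_{\ov\Q}\ov\Q_p$ by a character
\[
x_h:Z\to\ov\Z_p .
\]
The ring $Z$ also acts on $N^{\pm}$, and we have
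\begin{equation}\label{eq, linear}
(z\mu)(v_h)=x_h(z)\mu(v_h)\qquad(z\in Z,\ \mu\in N).
\end{equation}

\subsection{Growth of coinvariants}
The group $K_1$ is uniform of dimension three. So the graded ring of $k[\![K_1]\!]$ for its augmentation ideal $J$ is a polynomial ring in three variables, and $J^{3p^{m-1}}$ maps to zero in $k[K_1/K_m]$. For a finitely generated $k[\![K_1]\!]$-module $Y$, let $d(Y)$ be the Krull dimension of its graded module. This does not increase on passing to subquotients, and $Y$ is finite if $d(Y)\le0$. By the additivity of multiplicities,
\begin{equation}\label{eq, drop}
d(Y/bY)<d(Y)\quad\text{if $Y\neq0$ and $b$ is an injective endomorphism of $Y$.}
\end{equation}
The next lemma and its proof are essentially due to Hu \cite{Hu}.

\begin{lem}\label{lem, growth}
Let $Y\in\fC$ be killed by $\varpi$, and let $m\geq1$.
\begin{enumerate}
\item If $d(Y)\le1$, then $Y$ has finite length and $\dim_kY_{K(m,m)}\ll_Y m$.
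\item If $d(Y)\le2$, then $\dim_kY_{K(m,m)}\ll_Y mp^m$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a non-zero subobject of $Y$ whose annihilator in $Z$ is maximal among such annihilators. Any element of $Z$ outside this annihilator acts injectively on the subobject. Since $Y$ is Noetherian and coinvariants are right exact, we may thus assume that either $\fm Y=0$, or some $b\in\fm$ is injective on $Y$.

Suppose that $d(Y)\le1$. If $\fm Y=0$, then $Y$ has finite length by \eqref{eq, finite length}. Otherwise $Y/b^jY$ is finite for all $j$ by \eqref{eq, drop}. The group $G^+$ has no non-trivial finite quotient, so it acts trivially on $Y=\varprojlim_j Y/b^jY$. As $G^+\cap K$ is open in $K$, it follows that $Y$ is finite. Hence $Y$ has finite length in both cases.

For the bound in part (1), it now suffices to bound the invariants of the members of $\fB$ under $K(m,m)=t^mK(0,2m)t^{-m}$. This group has $2m+1$ orbits on $\mathbb{P}^1(\Q_p)$, which settles the case of an induced representation. For $\St=\Ind(1\otimes 1)/\mathbf 1$, note in addition that $\dim_k\rH^1(K(m,m),k)\le3$, since $K(m,m)$ is topologically generated by three elements.

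For part (2), we may assume that $b\in\fm$ is injective on $Y$. Then part (1) applies to $Y/bY$. As $Y/JY$ is finite, we have $b^cY\subset JY$ for some $c$, and so $b^{cj}Y\subset J^jY$ for all $j$. Since $K_m\subset K(m,m)$, the element $b^{3cp^{m-1}}$ kills $Y_{K(m,m)}$. Therefore
\[
\dim_kY_{K(m,m)}\le 3cp^{m-1}\dim_k(Y/bY)_{K(m,m)}\ll_Y mp^m.\qedhere
\]
\end{proof}

\begin{prop}\label{prop, zeros}
Let $z\in Z$ be such that $x_{h_0}(z)\neq0$ for some $h_0\in\bigcup_n\CF_n$. Then
\[
\#\{h\in\CF_n\mid x_h(z)=0\}\ll_z np^{n/2}.
\]
\end{prop}
\begin{proof}
The element $z$ is non-zero on $M$. So it acts as $\varpi^jz'$ for a $G$-equivariant endomorphism $z'$ of $M$ which is non-zero modulo $\varpi$. Since $P$ is a torsion-free $p$-adic analytic pro-$p$ group, the ring $k[\![P]\!]$ is a domain \cite[Thm.~C]{AB}. By Lemma~\ref{lem, M}, the map $z'$ is thus injective on $M/\varpi M$. Hence $Y=M/(\varpi M+z'M)$ satisfies $d(Y)\le2$ by \eqref{eq, drop}.

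Put $m=\lceil n/2\rceil$. The functions $t^mv_h$, for $h\in\CF_n$ with $x_h(z)=0$, are linearly independent, fixed by $K(m,m)$ and killed by $z'$. Their number is at most
\[
\operatorname{rank}_{\CO}(M/z'M)_{K(m,m)}\le\dim_kY_{K(m,m)},
\]
and Lemma~\ref{lem, growth} concludes the proof.
\end{proof}

\section{Signed invariant measures}\label{s, signed}
In this section we determine the fibres of $N^{\pm}$ at a newform (see Proposition~\ref{prop, fibre}) and deduce Theorem~\ref{thm, measure}.

\subsection{Homology of the torus}
Let $e\in\CO[T_0]$ be the idempotent which averages over the torsion subgroup of $T_0$, and let $\tau$ be a topological generator of $T_0\cap P\cong\Z_p$.

\begin{defn}
For $Y\in\fC$, let $\rH_i(Y)$ be the $i$-th homology of the Koszul complex of the commuting operators $\tau-1$ and $t-1$ on $eY$.
\end{defn}

These are compact $Z$-modules, and a short exact sequence in $\fC$ gives a long exact sequence. We have $\rH_0(Y)=Y_T$, and an exact sequence
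\begin{equation}\label{eq, H1}
0\to (Y^{t=1})_{T_0}\to\rH_1(Y)\to (Y/(t-1)Y)^{T_0}\to0 .
\end{equation}
The operator $\tau-1$ is injective on $M\cong\CO[\![P]\!]$. Taking homology in the other order, we obtain
\[
\rH_1(M)=(M_{T_0})^{t=1}=N .
\]
Let $x_{\mathbf 1}:Z\to\CO$ be the character by which $Z$ acts on the trivial representation.

\begin{lem}\label{lem, homology}
Let $Y\in\fC$.
\begin{enumerate}
\item The $Z$-modules $\rH_i(Y)$ are finitely generated.
\item The module $Y/(t-1)Y$ is a quotient of $Y_{G^+}$, which is finitely generated over $\CO$. The ring $Z$ acts on $\rH_0(Y)$ through $x_{\mathbf 1}$.
\end{enumerate}
\end{lem}
\begin{proof}
In a principal series representation over $k$, the functions vanishing at $0,\infty\in\mathbb{P}^1(\Q_p)$ form a $T$-stable subspace of codimension two, isomorphic to $C_c^\infty(T,k)$. Its dual is $\prod_{\Z}k[\![T_0]\!]$, with $t$ acting by the shift. On the $e$-part of this dual, $\tau-1$ is injective with cokernel $\prod_{\Z}k$, and on the latter $t-1$ is surjective with kernel $k$. It follows that $\rH_i(Y)$ is finite if $Y$ is dual to a member of $\fB$. By \eqref{eq, finite length}, the same holds whenever $\fm Y=0$.

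Let $z_1,\dots,z_r$ generate $\fm$. We prove part (1) for the objects killed by $z_1,\dots,z_j$, by descending induction on $j$. The case $j=r$ has just been treated. For $j<r$, multiplication by $z=z_{j+1}$ factors as
\[
\rH_i(Y)\to\rH_i(zY)\to\rH_i(Y).
\]
The two cokernels embed into $\rH_{i-1}(Y[z])$ and $\rH_i(Y/zY)$, which are finitely generated by induction. So $\rH_i(Y)/z\rH_i(Y)$ is finitely generated, and the topological Nakayama lemma gives part (1).

A smooth vector fixed by $t$ is fixed by all $u(x)$ and $u^-(x)$, and so by $G^+$. Dually, $Y/(t-1)Y$ is a quotient of $Y_{G^+}$. The latter is finitely generated over $\CO$ because $G^+\cap K$ is open in $K$. Since $G=TG^+$, we get $\rH_0(Y)=Y_G$. This is a quotient of a sum of copies of the trivial representation $\CO$, proving part (2).
\end{proof}

\subsection{The fibre at a newform}
Fix $h_0\in\bigcup_n\CF_n$, and enlarge $L$ so that $v_{h_0}$ is $L$-valued. Let $\fp$ be the kernel of $x_{h_0}:Z\to\CO$. Since $(\fp,\varpi)=\fm$, the reduction of the unit ball of $H[\fp]$ has finite length by \eqref{eq, finite length}. Its constituents are absolutely irreducible. So the length of $H[\fp]$ is finite and stays bounded under extension of scalars. Enlarging $L$ again, we assume that the constituents of $H[\fp]$ are absolutely irreducible.

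\begin{lem}\label{lem, mult one}
We have $H[\fp]\cong\Pi(V)$ for an absolutely irreducible two-dimensional $V$. Moreover, $x_{h_0}\neq x_{\mathbf 1}$.
\end{lem}
\begin{proof}
Let $\Pi$ be an irreducible closed subrepresentation of the closed $G$-span of $v_{h_0}$, and let $\ov\Pi$ be the reduction of $\Pi\cap C(X,\CO)$. Then $\ov\Pi$ embeds in $C^\infty(X,k)$. So its socle is $\mathbf 1$, and $\dim_k\ov\Pi^P=1$.

We check that $\Pi$ is not ordinary. If it were a character, it would consist of constant functions, whose Hecke eigenvalues differ from those of $h_0$. It is not a twist of the continuous Steinberg representation, as $\ov\Pi$ contains $\mathbf 1$. If it were induced, then $\ov\Pi$ would be a non-split extension of $\St$ by $\mathbf 1$. The only such extension is $\Ind(1\otimes1)$, since $\mathrm{Ext}^1_G(\St,\mathbf 1)$ is one-dimensional \cite[\S10.1]{Pa}. But $\Ind(1\otimes 1)^P$ has dimension two.

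By Theorem~\ref{thm, Pa}\,(3), every constituent of $H[\fp]$ is therefore isomorphic to $\Pi\cong\Pi(V)$. In particular, $H[\fp]$ does not contain the constants, and so $x_{h_0}\neq x_{\mathbf 1}$.

Each constituent contributes a copy of $\mathbf 1$ to the reduction of the unit ball of $H[\fp]$, whose dual is a quotient of $M/\fm M$. The multiplicity of $\mathbf 1$ in $M/\fm M$ is $\dim_k\Hom(\CP,M/\fm M)$. Since $\CP$ is projective and surjects onto $M$, this $Z$-module is a quotient of $\End(\CP)=Z$. It is killed by $\fm$, and so has dimension at most one. Hence $H[\fp]=\Pi$.
\end{proof}

We use the following property of Colmez's construction (see \cite[\S II]{Co} and \cite[Rem.~V.14]{CD}). For $V$ absolutely irreducible of dimension two, there is an isomorphism
\begin{equation}\label{eq, Colmez}
(\Pi(V)^*)^{t=1}\cong \rH^1_{\rm Iw}(\Q_p,V^*(1))
\end{equation}
of $\CO[\![T_0]\!][1/p]$-modules, where $T_0\cong\Z_p^\times$ is identified with $\mathrm{Gal}(\Q_p(\mu_{p^\infty})/\Q_p)$. The right-hand side is finitely generated of rank two. Its torsion submodule is the space of invariants of $V^*(1)$ over $\Q_p(\mu_{p^\infty})$ (cf.~\cite[\S3.2]{PR}), which vanishes by irreducibility. Thus its $T_0$-coinvariants have dimension two. This conclusion is independent of how $V\mapsto\Pi(V)$ is normalised.

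\begin{prop}\label{prop, fibre}
For each sign $\varepsilon$, the $L$-vector space $N^\varepsilon_\fp/\fp N^\varepsilon_\fp$ is one-dimensional.
\end{prop}
\begin{proof}
Generators $z_1,\dots,z_r$ of $\fp$ give a surjection $M^r\to\fp M$, with kernel $Y$ say. We have exact sequences
\[
N^r\to\rH_1(\fp M)\to\rH_0(Y),\qquad \rH_1(\fp M)\to N\to\rH_1(M/\fp M).
\]
By Lemmas~\ref{lem, homology}\,(2) and~\ref{lem, mult one}, we have $\rH_0(Y)_\fp=0$. Localising at $\fp$, we obtain an injection
\[
N_\fp/\fp N_\fp\hookrightarrow\rH_1(M/\fp M)[1/p].
\]
Now $(M/\fp M)[1/p]=\Pi(V)^*$ and $\Pi(V)^{G^+}=0$. So by Lemma~\ref{lem, homology}\,(2), the last term of \eqref{eq, H1} for $M/\fp M$ is finite. In view of \eqref{eq, Colmez}, it follows that $\dim_LN_\fp/\fp N_\fp\le2$.

It remains to show that neither sign contributes zero. The $Z$-module $N^\varepsilon$ is finitely generated by Lemma~\ref{lem, homology}\,(1). If its fibre at $\fp$ vanished, it would be killed by some $z\notin\fp$. By Proposition~\ref{prop, detect}\,(2) and \eqref{eq, linear}, we would then have $x_h(z)=0$ for all $n$ and all $h\in\CF_n^\varepsilon$. This contradicts Proposition~\ref{prop, zeros} and Lemma~\ref{lem, count}.
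\end{proof}

\subsection{Main result}
\begin{proof}[Proof of Theorem~\ref{thm, measure}]
After scaling, we have $\mu\in N^\varepsilon$. By Proposition~\ref{prop, detect}\,(1), there is a newform $h_0$ with $\mu(v_{h_0})\neq0$. Take $L$ and $\fp$ as above. Evaluation at $v_{h_0}$ factors through $N^\varepsilon_\fp/\fp N^\varepsilon_\fp$, so $\mu$ spans this line. By Nakayama's lemma and finite generation, there is $z\in Z\setminus\fp$ such that
\[
zN^\varepsilon\subset Z\mu .
\]
Let $h\in\CF_n^\varepsilon$ satisfy $\mu(v_h)=0$. By Proposition~\ref{prop, detect}\,(2), there is $\mu'\in N^\varepsilon$ with $\mu'(v_h)\neq0$. Since $z\mu'\in Z\mu$, the relation \eqref{eq, linear} gives $x_h(z)\mu'(v_h)=0$. Hence $x_h(z)=0$, and Proposition~\ref{prop, zeros} bounds the number of such $h$.
\end{proof}

\section{The triple product measure}\label{s, triple}
In this section we attach an invariant measure to a pair $(f,g)$ satisfying Assumption~\ref{ass}, and prove Theorems~\ref{thm, triple} and~\ref{thm, adjoint}.

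\subsection{Construction}
\subsubsection{Test vectors}
Write $\sigma_f=\pi_f\otimes\sigma_f^p$ and $\sigma_g=\pi_g\otimes\sigma_g^p$.

\begin{lem}\label{lem, tensor}
There is a non-zero $U$-invariant tensor $\theta\in\sigma_f^p\otimes\sigma_g^p$. If $f=g$, it may be taken to be symmetric.
\end{lem}
\begin{proof}
All local components are self-dual. So it suffices to find, for each $\ell\neq p$, an irreducible representation of the factor of $U$ at $\ell$ which occurs in both, and which is trivial for almost all $\ell$. At $2$, this is Assumption~\ref{ass}\,(1). At odd $\ell$, the restrictions to $\PGL_2(\Z_\ell)$ of two infinite-dimensional irreducible representations of $\PGL_2(\Q_\ell)$ agree up to finitely many constituents \cite{Ca2}. If both are unramified, we take the trivial one.

Suppose that $f=g$, and let $U'$ be an open normal subgroup of $U$ with $(\sigma_f^p)^{U'}\neq0$. The form $\int_{\CX}\varphi\varphi'$ on $\sigma_f^{KU'}\cong(\sigma_f^p)^{U'}$ is symmetric, non-degenerate and $U$-invariant. We take its dual tensor.
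\end{proof}

Fix such a $\theta=\sum_i\varphi_i^p\otimes\psi_i^p$, with the $\varphi^p_i$ linearly independent and the $\psi^p_i$ non-zero. Let $\alpha$ be the unit root of $x^2-a_p(f)x+p$. By Assumption~\ref{ass}\,(2), there are eigenvectors $v\in\pi_f^I$ and $v'\in\pi_g^I$ of $U_p=\sum_{x\in\Z_p/p\Z_p}u(x)t$ with eigenvalue $\alpha$. If $f=g$, we take $v=v'$. Put
\[
\varphi_i=v\otimes\varphi_i^p\in\sigma_f,\qquad\psi_i=v'\otimes\psi_i^p\in\sigma_g .
\]

\subsubsection{The measure}
For $a,b\geq1$, the functions $t^a\varphi_i$ and $wt^b\psi_i$ on $\CX$ are fixed by $K(a,b)$. As $\theta$ is $U$-invariant,
\[
\Phi_{a,b}=\alpha^{-a-b}\sum_i(t^a\varphi_i)\cdot(wt^b\psi_i)
\]
is a function on $X/K(a,b)$.

\begin{defn}
For a function $F$ on $X/K(a,b)$, put
\begin{equation}\label{eq, mu}
\mu_{f,g}(F)=p^{a+b}\int_XF\,\Phi_{a,b}.
\end{equation}
\end{defn}

\begin{prop}\label{prop, measure}
The formula \eqref{eq, mu} defines a bounded $T$-invariant measure on $X/T_0$, with values in a finite extension of $\Q_p$.
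\end{prop}
\begin{proof}
We have
\[
\sum_{x\in p^a\Z_p/p^{a+1}\Z_p}u(x)t^{a+1}\varphi_i=t^aU_p\varphi_i=\alpha t^a\varphi_i,
\]
and these elements $u(x)$ fix $F$ and $wt^b\psi_i$. So $p\int F\Phi_{a+1,b}=\int F\Phi_{a,b}$. Likewise, summing over $u^-(x)$ for $x\in p^b\Z_p/p^{b+1}\Z_p$ gives $p\int F\Phi_{a,b+1}=\int F\Phi_{a,b}$. Thus $\mu_{f,g}$ is well defined on $C^\infty(X/T_0,\ov\Q)$. It is $t$-invariant because $t\Phi_{a,b+1}=\Phi_{a+1,b}$.

The functions $\varphi_i$ and $\psi_i$ take finitely many values, and $\alpha$ is a unit. So the values of all the $\Phi_{a,b}$ lie in a bounded subset of a finite extension of $\Q_p$. Boundedness now follows from \eqref{eq, volume}.
\end{proof}

\subsection{Non-vanishing of the signed parts}
Put $\mu_{f,g}^{\varepsilon}=\mu_{f,g}+\varepsilon w\mu_{f,g}$. The measure $w\mu_{f,g}$ is given by \eqref{eq, mu} with $\Phi_{a,b}$ replaced by $w\Phi_{b,a}$, that is, with $\varphi_i$ and $\psi_i$ interchanged.

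\begin{prop}\label{prop, nonzero}\leavevmode
\begin{enumerate}
\item If $g$ is not a twist of $f$, then $\mu_{f,g}^{+}\neq0$ and $\mu_{f,g}^-\neq0$.
\item We have $\mu_{f,f}^+\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\mu^\varepsilon_{f,g}=0$, where $\varepsilon=+1$ in part (2). For $y,y'\in\CX$, put
\[
S(y,y')=\sum_i\varphi_i(y)\psi_i(y')+\varepsilon\sum_i\psi_i(y)\varphi_i(y').
\]
Then $S(xt^a,xwt^b)=0$ for all $x\in\CX$ and $a,b\geq1$. Equivalently,
\begin{equation}\label{eq, S}
S(y,ywt^n)=0\qquad(y\in\CX,\ n\geq2).
\end{equation}
Let $U'\subset U$ be an open subgroup fixing all $\varphi_i$ and $\psi_i$, so that $S$ is $IU'$-invariant in each variable. Let $\Omega\subset\CX$ be any of the finitely many $GU'$-orbits, which are open.

We first show that $S$ vanishes on $\Omega\times\Omega$. Let $y,y'\in\Omega$. Considering determinants, we have $G=IwG^+\cup IwtG^+$. So for some $j\in\{0,1\}$, the open set $yIU'wt^j$ meets $y'G^+U'$. By the Howe--Moore theorem \cite{HM}, the element $t^2\in G^+$ is mixing on the compact homogeneous $G^+$-space $y'G^+U'/U'$. Hence $yIU'wt^{j+2m}$ meets $y'IU'$ for large $m$, and \eqref{eq, S} gives $S(y,y')=0$. In other words,
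\begin{equation}\label{eq, tensor}
\sum_i\varphi_i|_\Omega\otimes\psi_i|_\Omega+\varepsilon\sum_i\psi_i|_\Omega\otimes\varphi_i|_\Omega=0 .
\end{equation}

Let $B^1$ be the group of elements of reduced norm one. By strong approximation, $\Omega$ is stable under the image of $B^1(\A_{\mathrm f})$. So its indicator function is a finite sum $\sum_\chi c_\chi\chi$ over automorphic characters $\chi$ of $\bG$, all of order at most two, with $c_1=\mathrm{vol}(\Omega)\neq0$. As $f$ has no CM, the twists $\sigma_f\otimes\chi$ are pairwise non-isomorphic. Hence restriction to $\Omega$ is injective on $\sigma_f$, and the $\varphi_i|_\Omega$ are linearly independent.

In part (1), no twist of $\sigma_f$ is isomorphic to a twist of $\sigma_g$. So $\sigma_f|_\Omega\cap\sigma_g|_\Omega=0$, and the two sums in \eqref{eq, tensor} vanish separately. In part (2) the two sums are equal, as $\theta$ is symmetric. In either case
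\[
\sum_i\varphi_i|_\Omega\otimes\psi_i|_\Omega=0,
\]
and so $\psi_i|_\Omega=0$ for all $i$. Since $\Omega$ is arbitrary, this contradicts $\psi_i\neq0$.
\end{proof}

\subsection{Central values}
We recall one direction of Jacquet's conjecture, proved by Harris and Kudla \cite{HK}: if the period $\int_{\CX}\varphi\psi\xi$ is non-zero for some $\varphi\in\sigma_f$, $\psi\in\sigma_g$ and $\xi\in\sigma_h$, then $L(\frac12,f\times g\times h)\neq0$.

\begin{proof}[Proof of Theorems~\ref{thm, triple} and~\ref{thm, adjoint}]
By \eqref{eq, mu}, the number $\mu^\varepsilon_{f,g}(v_h)$ is a linear combination of such periods. Therefore
\[
L(\tfrac12,f\times g\times h)=0\quad\Longrightarrow\quad\mu^{+}_{f,g}(v_h)=\mu^{-}_{f,g}(v_h)=0 .
\]

Suppose that $g$ is not a twist of $f$. By Propositions~\ref{prop, measure} and~\ref{prop, nonzero}\,(1), Theorem~\ref{thm, measure} applies to both $\mu_{f,g}^+$ and $\mu_{f,g}^-$. Since $\CF_n=\CF_n^+\cup\CF_n^-$, Theorem~\ref{thm, triple} follows.

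For $f$ as in Theorem~\ref{thm, adjoint}, the pair $(f,f)$ satisfies Assumption~\ref{ass}, and Theorem~\ref{thm, measure} applies to $\mu_{f,f}^+$. Hence $L(\frac12,f\times f\times h)\neq0$ for all but $O_f(n5^{n/2})$ of the forms $h\in\CF_n^+$. Both factors in \eqref{eq, factor} are entire, and so $L(\frac12,\Ad f\times h)\neq0$ for the same forms.
\end{proof}

\begin{thebibliography}{BKNO}
\bibitem[AB]{AB} K. Ardakov and K. A. Brown, \textit{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem[BF]{BF} O. Balkanova and D. Frolenkov, \textit{Non-vanishing of automorphic $L$-functions of prime power level}, Monatsh. Math. \textbf{185} (2018).
\bibitem[BD]{BD} M. Bertolini and H. Darmon, \textit{Heegner points on Mumford--Tate curves}, Invent. Math. \textbf{126} (1996).
\bibitem[BKNO]{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \textit{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
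\bibitem[CE]{CE} F. Calegari and M. Emerton, \textit{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009).
\bibitem[Ca1]{Ca1} W. Casselman, \textit{On some results of Atkin and Lehner}, Math. Ann. \textbf{201} (1973).
\bibitem[Ca2]{Ca2} W. Casselman, \textit{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. \textbf{206} (1973).
\bibitem[Co]{Co} P. Colmez, \textit{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).
\bibitem[CD]{CD} P. Colmez and G. Dospinescu, \textit{Compl\'et\'es universels de repr\'esentations de $\GL_2(\Q_p)$}, Algebra Number Theory \textbf{8} (2014).
\bibitem[Em]{Em} M. Emerton, \textit{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).
\bibitem[FW]{FW} B. Feigon and D. Whitehouse, \textit{Exact averages of central values of triple product $L$-functions}, Int. J. Number Theory \textbf{6} (2010).
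\bibitem[HK]{HK} M. Harris and S. Kudla, \textit{On a conjecture of Jacquet}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[HM]{HM} R. Howe and C. Moore, \textit{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).
\bibitem[Hs]{Hs} M.-L. Hsieh, \textit{Hida families and $p$-adic triple product $L$-functions}, Amer. J. Math. \textbf{143} (2021).
\bibitem[Hu]{Hu} Yongquan Hu, \textit{Multiplicities of cohomological automorphic forms on $\GL_2$ and mod $p$ representations of $\GL_2(\Q_p)$}, J. Eur. Math. Soc. \textbf{23} (2021).
\bibitem[HMN]{HMN} Yueke Hu, P. Michel and P. Nelson, \textit{The subconvexity bound for triple product and Rankin--Selberg $L$-functions}, preprint, 2022.
\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \textit{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000).
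\bibitem[KS]{KS} N. Katz and P. Sarnak, \textit{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. \textbf{36} (1999).
\bibitem[Kh]{Kh} R. Khan, \textit{Simultaneous non-vanishing of $GL(3)\times GL(2)$ and $GL(2)$ $L$-functions}, Math. Proc. Cambridge Philos. Soc. \textbf{152} (2012).
\bibitem[Li]{Li} X. Li, \textit{The central value of the Rankin--Selberg $L$-functions}, Geom. Funct. Anal. \textbf{18} (2009).
\bibitem[Lo]{Lo} D. Loeffler, \textit{$p$-adic $L$-functions in universal deformation families}, Ann. Math. Qu\'e. \textbf{47} (2023).
\bibitem[Ma]{Ma} S. Marshall, \textit{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).
\bibitem[Pa]{Pa} V. Pa\v{s}k\=unas, \textit{The image of Colmez's Montreal functor}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{118} (2013).
\bibitem[PR]{PR} B. Perrin-Riou, \textit{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques sur un corps local}, Invent. Math. \textbf{115} (1994).
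\bibitem[Pr]{Pr} D. Prasad, \textit{Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. \textbf{75} (1990).
\bibitem[Ro]{Ro} D. Rohrlich, \textit{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. \textbf{75} (1984).
\bibitem[Ru]{Ru} K. Rubin, \textit{Local units, elliptic units, Heegner points and elliptic curves}, Invent. Math. \textbf{88} (1987).
\bibitem[Va]{Va} V. Vatsal, \textit{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).
\end{thebibliography}

\end{document}
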